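\documentclass{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\newcommand{\abs}[1]{\left\lvert{#1}\right\rvert}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\DeclareMathOperator{\fix}{Fix}
\DeclareMathOperator{\inter}{int}
\newcommand{\mc}{\mathcal}
\renewcommand{\hat}{\widehat}
\newcommand{\til}{\widetilde}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sm}{\setminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{theoremain}{Theorem}
\renewcommand{\thetheoremain}{\Alph{theoremain}}

\title[Arbitrary rational pseudo-rotations]{Bounded deviations for arbitrary rational pseudo-rotations of the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the rational pseudo-rotations of the two-torus by their deviations from the rigid rotation, with no assumption of conservation, recurrence or regularity. When the rotation vector is $(0,0)$, either the fixed point set is fully essential, or all forward displacements in the universal covering lie within a uniform distance of a line of rational slope or of a half-line of irrational slope. This removes the area-preserving hypothesis from a theorem of Koropecki and Tal, and it settles the remaining case of the bounded deviation problem for torus homeomorphisms with a periodic point. In particular, a real analytic diffeomorphism homotopic to the identity and having a periodic point either has a rotation set with nonempty interior or has uniformly bounded deviations in some direction. The proof combines forcing theory with a lemma which extends it to orbits that travel along the leaves of the transverse foliation.
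\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of Poincar\'e's theory of circle homeomorphisms rests on one estimate: every orbit of a lift stays within distance one of an orbit of a translation. For a homeomorphism $f$ of $\T^2=\R^2/\Z^2$ homotopic to the identity, with a lift $\hat f\colon\R^2\to\R^2$, the place of the rotation number is taken by the rotation set $\rho(\hat f)$ of Misiurewicz and Ziemian \cite{MZ}. This compact convex set consists of the limits of $(\hat f^{n_k}(z_k)-z_k)/n_k$ with $n_k\to\infty$. It only records motion at linear speed, and a basic question is whether slower unbounded motion can go unnoticed by it.

Suppose that $\rho(\hat f)$ has empty interior. We say that $f$ has \emph{bounded deviations in the direction} $v\neq 0$ if there are $\alpha\in\R^2$ and $M>0$ such that
$$\big|\big\langle \hat f^n(z)-z-n\alpha\,;v\big\rangle\big|\le M\quad\text{for all } z\in\R^2,\ n\in\Z.$$
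When $\rho(\hat f)$ is a nondegenerate segment, this holds in the perpendicular direction. For segments of rational slope containing rational points it was proved by Guelman, Koropecki and Tal \cite{GKT} for area-preserving maps, and by D\'avalos \cite{Davalos} in general. Salom\~ao and Tal \cite{ST} treated segments of irrational slope with a rational endpoint, and the recent preprint \cite{normal} covers all nondegenerate segments.

There remain the \emph{pseudo-rotations}, whose rotation set is a single vector. If this vector is not rational, the deviations may be unbounded in every direction, even for analytic maps \cite{KK}. If it is rational, a power of $f$ is \emph{irrotational}: it has a lift with rotation set $\{(0,0)\}$. Irrotational maps can also diffuse in all directions \cite{KTexample}. However, Koropecki and Tal \cite{KT} showed that if there is an invariant probability measure of full support, this requires the fixed point set to be \emph{fully essential}, meaning that every loop in its complement is contractible in $\T^2$. Their theorem was sharpened by Tal \cite{Tal} and by Le Calvez and Tal \cite{LT1}. Later, Liu and Tal \cite{LiuTal} considered maps without non-contractible periodic orbits and with nondegenerate fixed point set. They bounded the orbits of the nonwandering points of the lift, and described the area-preserving case on the torus.

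These results on irrotational maps use recurrence, either as a hypothesis or by restricting the orbits considered. Our first theorem applies to every orbit of every irrotational homeomorphism.

\begin{theoremain}\label{th:A}
Let $f\colon\T^2\to\T^2$ be an irrotational homeomorphism, and let $\hat f$ be its lift with $\rho(\hat f)=\{(0,0)\}$. At least one of the following is true:
\begin{itemize}
\item[(i)] $\fix(f)$ is fully essential.
\item[(ii)] There are a nonzero $v\in\Z^2$ and $M>0$ such that
$$\big|\big\langle \hat f^n(z)-z\,;v\big\rangle\big|\le M\quad\text{for all } z\in\R^2,\ n\in\Z.$$
\item[(iii)] There are a unit vector $\theta$ of irrational slope and $M>0$ such that
$$\big|\big\langle \hat f^n(z)-z\,;\theta^\perp\big\rangle\big|\le M\quad\text{and}\quad \big\langle \hat f^n(z)-z\,;\theta\big\rangle\ge -M$$
for all $z\in\R^2$ and $n\ge0$.
\end{itemize}
\end{theoremain}

Case (iii) does not appear in \cite{KT}, and it cannot be omitted. An example due to Fayad, described in \cite[\S1.2]{KT}, is obtained by stopping a minimal linear flow at one point; its time-one map satisfies (iii) only. Theorem \ref{th:A} says that, up to a bounded error, the one-way drift of this example is the only new behavior that appears once conservation is dropped.

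Together with the theorem of D\'avalos, our results answer the question above for all homeomorphisms with a periodic point.

\begin{theoremain}\label{th:B}
Let $f\colon\T^2\to\T^2$ be a homeomorphism homotopic to the identity which has a periodic point. At least one of the following is true:
\begin{itemize}
\item[(i)] $\fix(f^k)$ is fully essential for some $k\ge1$;
\item[(ii)] $f$ has bounded deviations in some direction;
\item[(iii)] the rotation set of $f$ has nonempty interior.
\end{itemize}
\end{theoremain}

In the last case $f$ has positive entropy \cite{LM}. Thus, outside the degenerate case (i), a periodic point turns any spreading in all directions, however slow it is assumed to be, into spreading at linear speed and positive entropy. The examples of \cite{KK} and \cite{KTexample} show that neither the periodic point nor case (i) can be dispensed with.

\subsection{The analytic case}
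For analytic maps the first alternative is not needed.

\begin{theoremain}\label{th:C}
Let $f$ be a real analytic diffeomorphism of $\T^2$ homotopic to the identity which has a periodic point. Then either its rotation set has nonempty interior, or $f$ has bounded deviations in some direction. In particular, every real analytic rational pseudo-rotation has bounded deviations in some direction.
\end{theoremain}

\subsection{Maps without non-contractible periodic orbits}
The three theorems are deduced from the next one, which makes no assumption on the rotation set. We write $\pi\colon\R^2\to\T^2$ for the projection; inessential sets are defined in \S\ref{sec:ess}.

\begin{theoremain}\label{th:D}
Let $\hat f$ be a lift of a homeomorphism of $\T^2$ homotopic to the identity. Suppose that $\pi(\fix(\hat f))$ is nonempty and inessential, and that
\begin{equation}\label{eq:H}
\hat f^q(z)\neq z+v\quad\text{for all } z\in\R^2,\ q\ge1,\ v\in\Z^2\sm\{0\}.
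\end{equation}
Then the set $\{\hat f^n(z)-z: z\in\R^2,\ n\ge0\}$ lies within a bounded distance of a line of rational slope or of a half-line of irrational slope.
\end{theoremain}

The bound depends on $f$, and the proof does not make it explicit.

\subsection{The method}
We use a transverse foliation of Le Calvez \cite{LC} and the forcing theory of Le Calvez and Tal \cite{LT1,LT2}, as do \cite{ST,LiuTal} and the work of Guih\'eneuf and Tal in higher genus \cite{GT}. By a theorem of \cite{LT2}, condition \eqref{eq:H} prevents a trajectory from crossing its own integer translates, in a sense determined by the foliation. The task is to convert this into a metric estimate for finite, possibly wandering, pieces of orbit.

The main obstacle is that leaves may be unbounded. An orbit can then travel far in the direction of the leaves, and cut across other orbits in the plane, while the foliation registers no crossing. Lemma \ref{lem:push} deals with this. It shows that such an orbit still forces a new connection between two of the trajectories it cuts, and it requires no information about the leaves met by that orbit. Two further ingredients adapt classical ideas: Lemma \ref{lem:bent} is a version of the ordering argument of Aubry--Mather theory, and Lemma \ref{lem:PB} is a Poincar\'e--Bendixson argument, close to the study of paths crossing the band of a transverse loop in \cite{LT1,LT2}.

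\subsection{Outline of the article}
Section \ref{sec:prelim} fixes notation. Section \ref{sec:geo} contains two lemmas on planar paths, with no dynamics. Section \ref{sec:forcing} presents the forcing results. In Section \ref{sec:mono} we show that each trajectory is almost monotone for one of finitely many linear functionals. Theorem \ref{th:D} is proved in Section \ref{sec:D}, and the other theorems in Section \ref{sec:ABC}.

\section{Notation and preliminaries}\label{sec:prelim}

For $v=(a,b)$ we write $v^\perp=(-b,a)$. A \emph{functional} is a linear map $\ell\colon\R^2\to\R$ of norm one; it is \emph{rational} if it vanishes on a nonzero vector of $\Z^2$. We often use that every disk of radius $1$ meets $\Z^2$. For a path $\gamma\colon[s,t]\to\R^2$ we write $\delta(\gamma)=\gamma(t)-\gamma(s)$, and we call the segment joining its endpoints the \emph{chord} of $\gamma$.

\subsection{Intersection numbers}
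Let $\alpha,\beta$ be paths in an oriented surface, neither of which contains an endpoint of the other. Their algebraic intersection number is denoted by $\alpha\wedge\beta$; a crossing counts $+1$ when $\beta$ passes from the right of $\alpha$ to its left. This number is unchanged by homotopies during which the condition on endpoints is kept. If $\til\alpha$ is a lift of $\alpha$ to a covering space, then $\alpha\wedge\beta$ is the sum of the numbers $\til\alpha\wedge\til\beta$ over all lifts $\til\beta$ of $\beta$. We also allow one of the paths to be a proper map $\Lambda$ defined on $\R$. In a plane, if $\Lambda\wedge\beta\neq0$, then the image of $\Lambda$ separates the endpoints of $\beta$.

\subsection{Essential and inessential sets}\label{sec:ess}
We follow the terminology of \cite{KTstrict}. A subset of $\T^2$ is \emph{inessential} if it has an open neighborhood all of whose loops are contractible in $\T^2$, and \emph{essential} otherwise. It is \emph{fully essential} if its complement is inessential. A compact inessential set lies in the interior of a finite union of disjoint closed disks: take an inessential compact subsurface containing it in its interior, and keep the maximal disks bounded by its boundary circles. In particular, a compact fully essential set is essential.

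\begin{lemma}\label{lem:annular}
If $\pi(\fix(\hat f))$ contains a compact set $K$ which is essential but not fully essential, then $\hat f$ satisfies the estimate in case (ii) of Theorem \ref{th:A}.
\end{lemma}

\begin{proof}
The complement of $K$ contains a non-contractible simple loop $c$, of class $u\in\Z^2$. The set $K$ separates the ends of the annulus $\T^2\sm c$, since otherwise it would lie in a disk. So $K$ lifts to a compact set $K'$ separating the ends of $\R^2/\Z u$. The homeomorphism induced by $\hat f$ fixes $K'$ and both ends. It therefore preserves each of the two unbounded components of the complement of $K'$, and the same holds for the integer translates of $K'$. Hence $\langle \hat f^n(z)-z\,;u^\perp\rangle$ is uniformly bounded.
\end{proof}

\section{Geometric results}\label{sec:geo}

Let $\ell$ be a functional and $A\ge1$. A path $\gamma$ in $\R^2$ is an \emph{$(A,\ell)$-graph} if every subpath $\beta$ satisfies
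$$\norm{\delta(\beta)}\le A\big(\ell(\delta(\beta))+A\big).$$
Along such a path $\ell$ never decreases by more than $A$, and any two of its points satisfy
\begin{equation}\label{eq:graph}
\norm{p-p'}\le A\big(\abs{\ell(p-p')}+A\big).
\end{equation}
A path is \emph{$W$-straight} if it stays within distance $W$ of its chord. Two paths \emph{cut with margin} $G>0$ if the endpoints of each are at distance greater than $G$ from the other, and their intersection number is not zero.

\begin{lemma}\label{lem:bent}
Given $A\ge1$ and $G>0$, there is $W>0$ with the following property. If an $(A,\ell)$-graph is not $W$-straight, then there are subpaths $\gamma_1,\gamma_2$ and a nonzero $v\in\Z^2$ such that $\gamma_1$ and $\gamma_2+v$ cut with margin $G$.
\end{lemma}

\begin{proof}
Write the path as $\gamma(t)=(x(t),y(t))$, $t\in[0,1]$, in orthonormal coordinates with $x=\ell$. Then $x(0)-A\le x(t)\le x(1)+A$. If $x(1)-x(0)\le1$, the diameter of $\gamma$ is bounded in terms of $A$, and there is nothing to prove. Otherwise the chord lies on the graph of an affine function $h$ whose slope is at most $A'=A(1+A)$ in absolute value. Put $g(t)=y(t)-h(x(t))$. The distance from $\gamma(t)$ to the chord is at most $\abs{g(t)}+A(1+A')$. So it suffices to find $\gamma_1$, $\gamma_2$ and $v$ when $M=\max\abs{g}$ is large in terms of $A$ and $G$. We may assume that $g(t_1)=M$.

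We have $g(0)=g(1)=0$ and $\abs{g(t)-g(s)}\le(A+A')\abs{x(t)-x(s)}+A^2$. Hence
$$k=\min\{x(t_1)-x(0),\ x(1)-x(t_1)\}$$
is large and positive. Choose $t_0<t_1<t_2$, with $t_0=0$ or $t_2=1$, such that $x(t_1)-x(t_0)=x(t_2)-x(t_1)=k$. Setting $p_i=\gamma(t_i)$, we get
$$2p_1-p_0-p_2=(0,e),\qquad e=2g(t_1)-g(t_0)-g(t_2)\ge M.$$
Let $\gamma_1=\gamma|_{[t_0,t_1]}$ and $\gamma_2=\gamma|_{[t_1,t_2]}$, and take $v\in\Z^2$ within distance $1$ of $(p_0-p_2)/2$. Since $k$ is large, $v\ne0$. The path $\gamma_1$ goes from $p_0$ to $p_1$, while $\gamma_2+v$ starts within distance $1$ of $p_0+(0,e/2)$ and ends within distance $1$ of $p_1-(0,e/2)$.

By \eqref{eq:graph} there is $r=r(A,G)$ such that, in the half-plane $\{x\le x(t_0)+G+2\}$, each of these two paths stays within distance $r$ of its initial point. The same holds in $\{x\ge x(t_1)-G-2\}$ for the final points. So if $e$ is large, the endpoints of each path are at distance greater than $G$ from the other. Moreover, no new intersections appear if we prolong both paths by horizontal rays, to the left from the initial points and to the right from the final points. The two pairs of rays come in opposite vertical orders, so the intersection number is $\pm1$.
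\end{proof}

We say that a sequence of paths $\sigma_k$ \emph{stretches along} a unit vector $\theta$ if $\norm{\delta(\sigma_k)}\to\infty$ and $\delta(\sigma_k)/\norm{\delta(\sigma_k)}\to\theta$.

\begin{lemma}\label{lem:long}
Let $\sigma_k$ be $W$-straight paths stretching along $\theta$, and let $\beta$ be a path with
$$\abs{\smash{\langle\delta(\beta)\,;\theta^\perp\rangle}}>2(W+G+2).$$
For every large $k$ there is $v\in\Z^2$ such that $\sigma_k+v$ and $\beta$ cut with margin $G$, and $(\sigma_k+v)\wedge\beta$ is the sign of $\langle\delta(\beta)\,;\theta^\perp\rangle$.
\end{lemma}

\begin{proof}
Choose $v$ so that the midpoints of the chords of $\sigma_k+v$ and $\beta$ are within distance $1$. For large $k$, the endpoints of $\sigma_k+v$ are far from $\beta$. The endpoints of $\beta$ lie on opposite sides of the line through the chord of $\sigma_k+v$, at distance greater than $W+G$ from it. Deforming $\sigma_k+v$ to its chord inside the $W$-neighborhood of the chord gives the intersection number.
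\end{proof}

\section{Some results relying on forcing theory}\label{sec:forcing}

From here to the end of Section \ref{sec:D}, we assume the hypotheses of Theorem \ref{th:D}.

\subsection{The transverse foliation}
By \cite{BCL}, there is an isotopy $(f_t)_{t\in[0,1]}$ of $\T^2$ from the identity to $f$, lifting to an isotopy $(\hat f_t)$ from the identity to $\hat f$, which is \emph{maximal}. This means that if $X$ is the set of points fixed by all the $f_t$, then no fixed point of $f$ outside $X$ describes a loop contractible in $\T^2\sm X$. The compact set $X$ is contained in $\pi(\fix(\hat f))$, and it is nonempty because $\hat f$ has a fixed point. After conjugating by a translation, we assume $\Z^2\subset\pi^{-1}(X)$.

Let $E$ be a finite union of disjoint closed disks containing $X$ in its interior. Let $\hat D$ be the component of $\R^2\sm\pi^{-1}(X)$ containing the connected set $\R^2\sm\pi^{-1}(E)$, and put $D=\pi(\hat D)$. The isotopy preserves $\hat D$, so a point outside $\hat D$ remains in one component of $\pi^{-1}(E)$. It is therefore enough to study the set
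$$\Delta=\{\hat f^n(z)-z: z\in\hat D,\ n\ge1\}.$$

A \emph{step} is a path $t\mapsto\hat f_t(z)$ with $z\in\hat D$. We fix $d\ge1$ larger than the diameter of every step. A \emph{trajectory} is the concatenation of the steps of $z,\hat f(z),\dots,\hat f^{n-1}(z)$, where $n\ge1$. A \emph{part} of a trajectory is a subpath which is a concatenation of some of its steps.

Let $\til D$ be the universal covering of $D$. It is a plane which also covers $\hat D$, and each deck transformation $T$ of $\til D\to D$ induces the translation of $\hat D$ by a vector $[T]\in\Z^2$. Distances, diameters and coordinates of objects in $\til D$ always refer to their projections to $\R^2$. Since $\hat D$ misses $\Z^2$,
\begin{equation}\label{eq:wind}
\text{every loop in $\til D$ projects to a loop of index zero about each point of $\Z^2$.}
\end{equation}
Let $\til f$ be the lift of $f|_D$ obtained by lifting the isotopy.

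By \cite{LC}, there is an oriented foliation of $D$ such that each step is homotopic in $\hat D$, with fixed endpoints, to a \emph{transverse path}, that is, a path crossing the leaves locally from right to left. We use the word leaf also for the lifted foliations of $\hat D$ and $\til D$. A leaf $\lambda$ of $\til D$ is a properly embedded line. It bounds two closed half-planes, $\lambda^-$ on its right and $\lambda^+$ on its left, and
$$\til f(\lambda^+)\subset\inter\lambda^+,\qquad \til f^{-1}(\lambda^-)\subset\inter\lambda^-.$$
A transverse path in $\til D$ meets each leaf at most once. If it meets $\lambda$ and later $\mu$, then $\lambda^-\subset\inter\mu^-$. Note that two half-planes bounded by leaves are disjoint as soon as the boundary of each has a point outside the other.

\subsection{Gates and crossings}
A \emph{gate} is a pair $(a,b)$ of leaves of $\til D$ with $a^-\cap b^+=\emptyset$. The half-planes $a^-$ and $b^+$ are its \emph{ends}. A point \emph{traverses} the gate if its $\til f$-orbit meets both ends. The \emph{gate of} a lifted trajectory is the pair of leaves through its initial and final points.

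Two gates $(a,b)$ and $(a',b')$ \emph{cross} if their four ends are pairwise disjoint and $\sigma\wedge\sigma'\ne0$, where $\sigma$ is a path from $a^-$ to $b^+$ avoiding the ends of $(a',b')$, and $\sigma'$ is a path from $a'^-$ to $b'^+$ avoiding the ends of $(a,b)$. We will use the following remarks freely.
\begin{itemize}
\item The number $\sigma\wedge\sigma'$ does not depend on the paths, because the ends are connected and the complement of the ends of a gate is simply connected.
\item If such paths are given with their endpoints on the four leaves, then the four ends are automatically disjoint.
\item Crossing gates still cross if their ends are replaced by smaller ones.
\end{itemize}
Two trajectories \emph{cross} if they have lifts whose gates cross. By the last remark, if parts of two trajectories cross, so do the trajectories.

Recall from \cite{LT1} that two transverse paths in $\til D$ \emph{intersect transversally} if they have subpaths, from $a$ to $b$ and from $a'$ to $b'$, meeting on a leaf $\phi$, with two properties. First, none of $a,a',\phi$ separates the other two, and likewise for $b,b',\phi$. Second, the order of $a,a'$ along $\phi$ is opposite to that of $b,b'$, where the order is read by joining the leaves to $\phi$ by disjoint arcs. The next statement is contained in \cite[Theorem M]{LT2}.

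\begin{theorem}[Le Calvez--Tal]\label{th:LT}
Let $\tau$ be a transverse path in $\til D$ from a point $x$ to $\til f^n(x)$, and let $T$ be a nontrivial deck transformation. If $\tau$ and $T(\tau)$ intersect transversally, then $\til f^q(y)=T^p(y)$ for some $y\in\til D$ and integers $q\ge1$, $p\ne0$.
\end{theorem}

\begin{proposition}\label{pro:self}
If a point traverses two gates $P$ and $P'$, and $P$ crosses $T(P')$, then $[T]=0$. In particular, if $\alpha,\beta$ are parts of one trajectory and $\alpha$ crosses $\beta+v$, where $v\in\Z^2$, then $v=0$.
\end{proposition}

\begin{proof}
Write $P=(a,b)$ and $T(P')=(a',b')$. Take a transverse path $\tau$ joining the endpoints of a sufficiently long piece of the given orbit. Then $\tau$ has a subpath $\sigma$ from $a$ to $b$, and $T(\tau)$ has a subpath $\sigma'$ from $a'$ to $b'$. The transverse path $\sigma$ starts outside $a'^-$ and finishes outside $b'^+$, so it avoids both. Likewise $\sigma'$ avoids $a^-\cup b^+$. Thus $\sigma\wedge\sigma'\neq0$, and the two paths meet on some leaf $\phi$.

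The half-planes $a^-,a'^-,\phi^+$ are pairwise disjoint, and so are $b^+,b'^+,\phi^-$. If the two orders along $\phi$ agreed, we could join $a$ to $b$ and $a'$ to $b'$ by disjoint arcs, each avoiding the ends of the other gate. This is impossible, so $\tau$ and $T(\tau)$ intersect transversally. Theorem \ref{th:LT} and \eqref{eq:H} give $[T]=0$.
\end{proof}

\subsection{Producing new orbits}\label{sec:new}
Let $\omega$ be a lifted trajectory from $x$ to $\til f^m(x)$, with gate $(a,b)$. Define
$$U(\omega)=b^+\cup\bigcup_{n\ge0}\til f^n(a^-),\qquad S(\omega)=a^-\cup\bigcup_{n\ge0}\til f^{-n}(b^+).$$
Both sets are connected and contain $a^-\cup b^+$. The first is forward invariant and the second is backward invariant. We can join $x$ to $\til f^m(x)$ by a path $\omega^u$ in $\til f^m(a^-)\subset U(\omega)$, and by a path $\omega^s$ in $\til f^{-m}(b^+)\subset S(\omega)$.

\begin{lemma}\label{lem:US}
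Let $\omega,\omega'$ be lifted trajectories whose gates $(a,b)$ and $(a',b')$ have pairwise disjoint ends. If no point traverses $(a,b')$, then $U(\omega)\cap S(\omega')=\emptyset$.
\end{lemma}

\begin{proof}
By hypothesis, the iterates of $a^-$ miss those of $b'^+$. The forward iterates of $a^-$ miss $a'^-$, because $a'^-$ is backward invariant and disjoint from $a^-$. Similarly, the backward iterates of $b'^+$ miss $b^+$. Finally, $b^+\cap a'^-=\emptyset$.
\end{proof}

Taking $\omega^u$ and $\omega'^s$ as the paths in the definition of crossing, we see that if the two gates cross, then some point traverses $(a,b')$. This is the forcing lemma of \cite{LT1}. It has the following consequence.

\begin{lemma}\label{lem:two}
Let $\alpha_1,\alpha_2$ be parts of a trajectory $\alpha$, with $\alpha_1$ finishing no later than $\alpha_2$ begins, and let $\beta_1,\beta_2$ be such parts of a trajectory $\beta$. If $\alpha_2$ crosses $\beta_1+v$ and $\alpha_1$ crosses $\beta_2+v'$, where $v,v'\in\Z^2$, then $v=v'$.
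\end{lemma}

\begin{proof}
We may assume $v=0$. Lift $\alpha$ and $\beta$ so that the gates of $\alpha_2$ and $\beta_1$ cross. Denote the gates of the lifts of $\alpha,\alpha_i,\beta,\beta_i$ by $(a,b)$, $(a_i,b_i)$, $(a',b')$, $(a_i',b_i')$. Then $(a,b)$ crosses $(a',b')$, so some point $x$ traverses $(a,b')$.

We have $a^-\subset a_1^-$. Moreover $b'^+\subset b_1'^+$ is disjoint from $a_2^-\supset b_1^-$, so $b'^+\subset b_1^+$. Hence $x$ traverses $(a_1,b_1)$. Symmetrically, $x$ traverses $(a_2',b_2')$. Since $(a_1,b_1)$ crosses $T(a_2',b_2')$ for some $T$ with $[T]=v'$, Proposition \ref{pro:self} gives $v'=0$.
\end{proof}

In the next lemma the two gates need not cross. A third orbit pushes one trajectory onto the other, and the gate of that orbit plays no role.

\begin{lemma}[Pushing]\label{lem:push}
For every trajectory $\omega$ there is $R>0$ with the following property. Let $\omega_1,\omega_2$ be lifts of integer translates of $\omega$, with gates $(a_1,b_1)$ and $(a_2,b_2)$, and let $\gamma$ be a lifted trajectory. Suppose that:
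\begin{enumerate}
\item each $\omega_i$ avoids the ends of the other gate, and $\gamma$ avoids all four ends;
\item $\gamma\wedge\omega_i\ne0$ for $i=1,2$;
\item $\omega_1$ and $\omega_2$ are at distance at least $R$ from each other and from the endpoints of $\gamma$.
\end{enumerate}
Then some point traverses $(a_1,b_2)$ or $(a_2,b_1)$.
\end{lemma}

\begin{proof}
For one lift of $\omega$, choose the paths $\omega^u,\omega^s$ and homotopies with fixed endpoints from that lift to each of them. Let $R$ exceed the diameter of the union of the images of these homotopies. Deck transformations carry these choices to paths $\omega_i^u,\omega_i^s$ and corresponding homotopies. Prolong $\omega_i$, $\omega_i^u$ and $\omega_i^s$ by the same half-leaves of $a_i$ and $b_i$, obtaining proper paths
$$\Lambda_i,\qquad \Lambda_i^u\subset U(\omega_i),\qquad \Lambda_i^s\subset S(\omega_i).$$
By (1) and (3), the four ends are pairwise disjoint and $\Lambda_1\cap\Lambda_2=\emptyset$. We will use twice the following observation.
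\begin{itemize}
\item[$(*)$] If $Y,Y'$ are disjoint nonempty closed subsets of $\til D$ and $z\notin Y\cup Y'$, it is impossible that $Y$ separates $z$ from $Y'$ and $Y'$ separates $z$ from $Y$.
\end{itemize}
To see this, follow a path from $z$ until it first meets $Y\cup Y'$.

Choose $y_i\in\gamma\cap\omega_i$. Since $\gamma\wedge\Lambda_1\neq0$, there is an endpoint $z$ of $\gamma$ such that the subpath of $\gamma$ between $z$ and $y_2$ has nonzero intersection number with $\Lambda_1$. In particular, $\Lambda_1$ separates $z$ from $\Lambda_2$. Similarly, there is an endpoint $z'$ such that the subpath between $z'$ and $y_1$ has nonzero intersection number with $\Lambda_2$, and $\Lambda_2$ separates $z'$ from $\Lambda_1$. By $(*)$, $z\ne z'$. Exchanging the indices if necessary, we have $z'=\til f^n(z)$ with $n\ge1$.

Suppose that no point traverses $(a_1,b_2)$. By Lemma \ref{lem:US}, the connected sets $U=U(\omega_1)$ and $S=S(\omega_2)$ are disjoint. By (1) and (3), the homotopy from $\Lambda_1$ to $\Lambda_1^u$ misses $z$ and $\omega_2$. Hence $\Lambda_1^u$ separates $z$ from $\omega_2$. As $\omega_2$ meets $S$ and $\Lambda_1^u\subset U$, it follows that $\Lambda_1^u$ separates $z$ from $S$. In the same way, $\Lambda_2^s$ separates $z'$ from $U$.

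Apply $\til f^n$ to the first of these facts. The closed set $Y=\til f^n(\Lambda_1^u)\subset U$ separates $z'$ from $\til f^n(S)\supset S\supset\Lambda_2^s$. On the other hand, $\Lambda_2^s$ separates $z'$ from $Y$. This contradicts $(*)$.
\end{proof}

\section{Monotonicity of trajectories}\label{sec:mono}

If some rational functional is bounded on $\Delta$, then Theorem \ref{th:D} holds. So in this section and the next we also assume that
\begin{equation}\label{eq:N}
\text{$\ell(\Delta)$ is unbounded for every rational functional $\ell$.}
\end{equation}
The goal of this section is the following result.

\begin{proposition}\label{pro:mono}
There are $C>0$ and a finite set $\mc L$ of functionals such that:
\begin{enumerate}
\item each $\ell\in\mc L$ varies by at most $C$ on every leaf, and is unbounded on $\Delta$;
\item for each trajectory there is $\ell\in\mc L$ such that $\ell(\delta(\beta))\ge-C$ for all its subpaths $\beta$;
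\item either all leaves have diameter at most $C$, or $\mc L$ has a single element.
\end{enumerate}
\end{proposition}

\subsection{Returns}
The isotopy is continuous and fixes $X$. So there is an open neighborhood $V$ of $X$ such that $f_t(V)\subset E$ for all $t$. Cover the compact set $D\sm V$ by open disks $B_1,\dots,B_r\subset D$, so small that each has a lift $\til B_s$ of diameter at most $1$ with
$$\til B_s\subset\inter\lambda_s^-,\qquad \til f(\til B_s)\subset\inter\lambda_s^+$$
for some leaf $\lambda_s$. This is possible because every $x\in\til D$ is joined to $\til f(x)$ by a transverse path.

Suppose that $z\in\hat B$ and $\hat f^n(z)\in\hat B+u$, where $\hat B$ is a component of some $\pi^{-1}(B_s)$, $n\geq1$ and $u\in\Z^2$. We call the trajectory from $z$ to $\hat f^{n+1}(z)$ a \emph{return} to $B_s$ with \emph{vector} $u$. Lift it starting in $\til B_s$. Then a transverse path through its successive orbit points meets $\lambda=\lambda_s$, and later $T(\lambda)$, for some $T$ with $[T]=u$. Sliding an endpoint along $T(\lambda)$, we obtain a transverse path from a point $x\in\lambda$ to $T(x)$. In particular, $u$ is the homology class of a transverse loop in $D$.

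\begin{lemma}\label{lem:return}
There is $C_1>0$ such that:
\begin{enumerate}
\item every element of $\Delta$ is within distance $C_1$ of a (possibly empty) sum of vectors of returns;
\item every trajectory of diameter greater than $C_1$ has a part which is a return of diameter at most $C_1$, with vector $u$ satisfying $0<\norm u\le C_1$.
\end{enumerate}
\end{lemma}

We call the returns in (2) \emph{short}.

\begin{proof}
Consider a finite piece of orbit. Take its first visit to $D\sm V$, say in $B_s$, and skip to its last visit to $B_s$. Then take the next visit to $D\sm V$, and repeat. There are at most $r$ skips. The displacement during each one is zero or within distance $1$ of the vector of a return. In each of the at most $r+1$ remaining intervals, all steps but the first start over $V$, so they lie in a single component of $\pi^{-1}(E)$. This proves (1), with some constant $C_0$.

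Now take a trajectory of diameter greater than $C_0+3d$ and discard its last step. It has a part whose endpoints are more than $C_0$ apart. A minimal such part has diameter at most $C_0+3d$. By the previous paragraph, this part followed by one more step contains a return with nonzero vector. So $C_1=C_0+4d+1$ works.
\end{proof}

\subsection{When the leaves are not uniformly bounded}
We prove Proposition \ref{pro:mono} assuming that the diameters of the leaves are not uniformly bounded. A \emph{leaf arc} is an injective, positively oriented path in a leaf of $\hat D$. If two leaf arcs meet, one contains an endpoint of the other, so they never cut with a positive margin. Also, $\beta\wedge\tau\ge0$ for a leaf arc $\beta$ and a transverse path $\tau$, whenever this number is defined.

By \eqref{eq:N} and Lemma \ref{lem:return}(1), there are transverse loops with linearly independent classes $u_1,u_2$. Apply Lemma \ref{lem:long} to the lifts of their powers. It shows that $\langle\delta(\beta)\,;u_i^\perp\rangle$ is bounded above, uniformly over all leaf arcs $\beta$, for $i=1,2$. Consequently there is $A$ such that all leaf arcs are $(A,\ell_0)$-graphs, where $\ell_0$ is the normalization of $-\langle\,\cdot\,;u_1^\perp+u_2^\perp\rangle$. By Lemma \ref{lem:bent}, there is $W$ such that all leaf arcs are $W$-straight.

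Choose leaf arcs stretching along some unit vector $\eta$, and let $\ell=\langle\,\cdot\,;\eta^\perp\rangle$. Lemma \ref{lem:long}, with $G=1$, gives
$$\abs{\ell(\delta(\beta))}\le2(W+3),\qquad \ell(\delta(\tau))\ge-2(W+3)$$
for every leaf arc $\beta$ and every transverse path $\tau$. Take $\mc L=\{\ell\}$ and $C=2(W+3)+2d$. It only remains to see that $\ell(\Delta)$ is unbounded.

If $\ell$ is rational, this is \eqref{eq:N}. Suppose it is not. The second inequality, applied to powers of transverse loops, shows that $\ell(u)\ge0$ for the vector $u$ of any return. As $\ell$ is injective on $\Z^2$, there is $c>0$ such that $\ell(u)\ge c$ for all short returns. Given $k$, a trajectory of sufficiently large diameter contains $kr$ non-overlapping short returns, and $k$ of them are returns to the same disk. The visits to that disk between them also contribute vectors with $\ell\ge0$. Hence $\sup\ell(\Delta)\ge kc-1$ for every $k$. \qed

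\subsection{When the leaves are uniformly bounded}
Now suppose that every leaf has diameter at most $C'$.

\begin{lemma}\label{lem:PB}
There is $C_2>0$ with the following property. Let $\alpha$ be a short return with vector $u$, and let $\ell$ be a functional with $\ell(u)=0$. Let $\beta_1,\beta_2$ be trajectories with $\ell(\delta(\beta_1))\ge C_2$ and $\ell(\delta(\beta_2))\le-C_2$. Then there are distinct nonzero $v_1,v_2\in\Z^2$ such that two of the trajectories $\alpha$, $\beta_1+v_1$, $\beta_2+v_2$ cross.
\end{lemma}

\begin{proof}
Take a lift $\til\alpha$, the leaf $\lambda$, the transformation $T$ and a transverse path $\Lambda_0$ from $x\in\lambda$ to $T(x)$, as in the definition of a return. The paths $\Lambda_k=T^k(\Lambda_0)$, $k\in\Z$, form a transverse line $\Lambda$, which is properly embedded because $u\neq0$. Every leaf meeting $\Lambda_0$ separates the endpoints of $\til\alpha$, so it meets $\til\alpha$. Therefore $\abs{\ell-c}\le C_1+C'$ on $\Lambda$, for some $c\in\R$.

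Put $C_2=2(C_1+2C')+4$. Since $\ell(\Z^2)$ meets every closed interval of length $1$, we can choose $v_1,v_2\in\Z^2$ such that:
\begin{itemize}
\item the endpoints of $\beta_i+v_i$ lie on opposite sides of $\{\abs{\ell-c}\le C_1+2C'\}$;
\item the numbers $0$, $\ell(v_1)$ and $\ell(v_2)$ are distinct.
\end{itemize}
These conditions persist if multiples of $u$ are added to the $v_i$.

The two translated trajectories have intersection numbers of opposite signs with the projection of $\Lambda$. So they have lifts going from one side of $\Lambda$ to the other, in opposite directions. Let $(a_i,b_i)$ be the gates of these lifts, and let $\tau_i$ be transverse paths with the same endpoints. The leaves $a_i,b_i$ miss $\Lambda$. As $\tau_i$ meets $\Lambda$, the ends $a_i^-$ and $b_i^+$ miss $\Lambda$ too.

Suppose that some $\tau_i$ misses all the leaves $T^k(\lambda)$. Then $\tau_i\wedge\Lambda_k\ne0$ for some $k$, and $\tau_i$ lies between $T^k(\lambda)$ and $T^{k+1}(\lambda)$. Thus $(a_i,b_i)$ crosses $(T^k(\lambda),T^{k+1}(\lambda))$, and hence the gate of $T^k(\til\alpha)$. So $\alpha$ crosses $\beta_i+v_i-ku$.

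Otherwise, after applying powers of $T$, both $\tau_1$ and $\tau_2$ meet $\lambda$. Then $a_i^-\subset\inter\lambda^-$ and $b_i^+\subset\inter\lambda^+$. The lines $\Lambda$ and $\lambda$ divide $\til D$ into four quadrants. The ends $a_1^-,b_1^+$ lie in two opposite quadrants, and $a_2^-,b_2^+$ lie in the other two. Joining each end to $x$ within its quadrant shows that the two gates cross.
\end{proof}

Let $\mc L$ be the finite set of functionals that vanish on some $u\in\Z^2$ with $0<\norm u\le C_1$. They are unbounded on $\Delta$ by \eqref{eq:N}. A trajectory of diameter greater than $C_1$ contains a short return; let $\ell$ vanish on its vector. By Lemma \ref{lem:PB} and Proposition \ref{pro:self}, the trajectory cannot have both a part with $\ell(\delta)\ge C_2$ and a part with $\ell(\delta)\le-C_2$. So along it, one of $\pm\ell$ never decreases by more than $C_2+2d$. Proposition \ref{pro:mono} holds with $C=\max\{C',C_1,C_2+2d\}$, and its proof is complete. \qed

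\section{Proof of Theorem \ref{th:D}}\label{sec:D}

We keep assumption \eqref{eq:N}, and take $C$ and $\mc L$ from Proposition \ref{pro:mono}. The first claim rules out long excursions along the level lines of $\ell\in\mc L$. It is the place where the pushing lemma is used.

\begin{claim}\label{cl:exc}
For each $\ell\in\mc L$ and $H>0$, the trajectories contained in $\{\abs\ell\le H\}$ have uniformly bounded diameter.
\end{claim}

\begin{proof}
Changing the sign of $\ell$ if necessary, we assume that $\ell(\Delta)$ is unbounded above. Call $\ell$ the height, and the orthogonal coordinate the abscissa. Put $N=H+C+2d+10$. Choose a trajectory $\omega$ that starts at a height within $1$ of $-9N$ and finishes at height at least $2N$. Let $\omega'$ be its initial part, up to the first orbit point of height at least $-5N$. Let $R\ge3$ be as in Lemma \ref{lem:push} for $\omega$.

Suppose the claim is false. Then $\{\abs\ell\le H\}$ contains trajectories whose endpoints have arbitrarily distant abscissae. For a suitable one, we can choose $v_1,v_2,v_3\in\Z^2$ with
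$$\abs{\ell(v_1)}\le1,\qquad\abs{\ell(v_2)-7N}\le1,\qquad\abs{\ell(v_3)}\le1,$$
so that the abscissa ranges of $\omega+v_1$, $\omega'+v_2$, $\omega+v_3$ lie in this order between the abscissae of its endpoints, with all four gaps at least $R$. Each of these three paths goes from below the band $\{\abs\ell\le H\}$ to above it. So each has intersection number $\pm1$ with any path in the band whose endpoints lie on opposite sides of its abscissa range.

Let $\gamma$ be a lift of the chosen trajectory. Take lifts $\omega_1,\omega_3$ of $\omega+v_1$ and $\omega+v_3$ with $\gamma\wedge\omega_i\neq0$. Let $\kappa$ be a subpath of $\gamma$ between a point of $\omega_1$ and a point of $\omega_3$, and take a lift $\omega_2$ of $\omega'+v_2$ with $\kappa\wedge\omega_2\ne0$. Denote the gate of $\omega_i$ by $(a_i,b_i)$. For $i=1,3$, let $(a_i,c_i)$ be the gate of the part of $\omega_i$ corresponding to $\omega'$. We call $a_i$, $b_i$, and $c_i$ when it is defined, the \emph{marked leaves} of $\omega_i$. Each has a point where $\abs\ell\ge N$, so it lies in one component of $\{\abs\ell>H+d+3\}$.

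\emph{A marked leaf of $\omega_i$ meets neither $\gamma$ nor $\omega_j$, for $j\ne i$.} For $\gamma$ this is clear from the heights. If the leaf met $\omega_j$, we would have a loop in $\til D$ formed by an arc of the leaf and subpaths of $\omega_j$, $\gamma$ and $\omega_i$. Choose $q\in\Z^2$ whose height lies strictly between the heights of $\gamma$ and those of the leaf, and whose abscissa lies strictly between the ranges of $\omega_i$ and $\omega_j$. Consider the horizontal ray from $q$ toward the side of $\omega_j$. It meets the projected loop only in the subpath of $\omega_j$, with intersection number $\pm1$. This contradicts \eqref{eq:wind}.

Now $\gamma$ meets $\omega_i$ in a step contained in $\{\abs\ell\le H+d\}$. This step misses the marked leaves, and for $i=1,3$ it comes after the part corresponding to $\omega'$. Looking at its endpoints, we see that it lies outside $a_i^-\cup b_i^+$, and inside $c_i^+$ when $i=1,3$. By the previous paragraph the same is true of $\gamma$, of $\omega_j$ for $j\neq i$, and of the marked leaves of $\omega_j$. In particular the six ends $a_i^-,b_i^+$ are pairwise disjoint.

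Lemma \ref{lem:push} applies to $\omega_1$, $\omega_3$ and $\gamma$. By symmetry, we may assume that some point $x$ traverses $(a_1,b_3)$. The half-plane $b_3^+$ misses $c_1$ and its boundary lies in $c_1^+$, so $b_3^+\subset c_1^+$. Therefore $x$ also traverses $(a_1,c_1)$.

Finally, join $a_1$ to $b_3$ by following $\omega_1$, then $\kappa$, then $\omega_3$. This path avoids $a_2^-\cup b_2^+$, and its intersection number with $\omega_2$ is $\pm\kappa\wedge\omega_2\neq0$. So $(a_1,b_3)$ crosses $(a_2,b_2)$. But $(a_2,b_2)=T(a_1,c_1)$ with $[T]=v_2-v_1\ne0$, contradicting Proposition \ref{pro:self}.
\end{proof}

\begin{claim}\label{cl:graph}
There is $A$ such that every trajectory is an $(A,\ell)$-graph for some $\ell\in\mc L$.
\end{claim}

\begin{proof}
Given a trajectory, take $\ell$ from Proposition \ref{pro:mono}(2), and let $\beta$ be a part. Cut $\beta$ at the first orbit point where $\ell$ has increased by at least $1$, and repeat. We obtain at most $\ell(\delta(\beta))+C+1$ pieces, on each of which $\ell$ varies by at most $C+d+1$. By Claim \ref{cl:exc}, applied to integer translates, the pieces have uniformly bounded diameter. This gives the required inequality for parts. Passing to arbitrary subpaths changes $\delta$ by at most $2d$.
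\end{proof}

\begin{claim}\label{cl:cut}
There is $G>0$ such that any two trajectories which cut with margin $G$ cross.
\end{claim}

\begin{proof}
We first find $G_0$ with the following property: if two lifted trajectories $\gamma_1,\gamma_2$ meet, and $x_1\in\gamma_1$ and $x_2\in\gamma_2$ lie on the same leaf, then $x_1$ and $x_2$ are at distance at most $G_0$.

If all leaves have diameter at most $C$, take $G_0=C$. Otherwise $\mc L=\{\ell\}$, and both paths are $(A,\ell)$-graphs. By \eqref{eq:graph}, in the band $\Sigma=\{\abs{\ell-\ell(x_1)}\le C+3\}$ the path $\gamma_i$ stays within distance $r_0=A(2C+3+A)$ of $x_i$. Put $G_0=2r_0+C+3$, and suppose that $x_1$ and $x_2$ are farther apart than $G_0$. Their abscissae then differ by more than $2r_0+3$. So a common point $y$ of the two paths lies outside $\Sigma$, say above it.

Choose $q\in\Z^2$ with $C<\ell(q)-\ell(x_1)<C+3$, whose abscissa is within $1$ of the average of those of $x_1$ and $x_2$. The horizontal line through $q$ misses the leaf. The projection of $\gamma_1$ meets this line only on one side of $q$, and that of $\gamma_2$ only on the other side. Consider the loop that goes from $x_1$ to $y$ along $\gamma_1$, on to $x_2$ along $\gamma_2$, and back along the leaf. It has index $\pm1$ about $q$, contradicting \eqref{eq:wind}.

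Now let $G=G_0+d$, and take two trajectories that cut with margin $G$. They have lifts $\gamma_1,\gamma_2$ with nonzero intersection number; let $y$ be a common point and $(a,b)$ the gate of $\gamma_1$. The endpoints of $\gamma_1$ are at distance greater than $G_0$ from $\gamma_2$, and also from a step of $\gamma_1$ containing $y$. So $a$ and $b$ miss both $\gamma_2$ and this step. The endpoints of the step lie between $a$ and $b$, hence $\gamma_2$ avoids $a^-\cup b^+$. Symmetrically, $\gamma_1$ avoids the ends of the gate of $\gamma_2$. Thus the gates cross.
\end{proof}

\begin{claim}\label{cl:straight}
There is $W$ such that every trajectory is $W$-straight.
\end{claim}

\begin{proof}
Take $W$ from Lemma \ref{lem:bent}, for $A$ and the margin $G+3d$. If a trajectory is not $W$-straight, it has subpaths $\gamma_1,\gamma_2$ such that $\gamma_1$ and $\gamma_2+v$ cut with that margin, for some $v\ne0$. Extend the subpaths to the nearest orbit points. The resulting parts have the same intersection number and cut with margin $G$. By Claim \ref{cl:cut} they cross, contradicting Proposition \ref{pro:self}.
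\end{proof}

It remains to compare different trajectories. Since $\Delta$ is unbounded, there are trajectories $\alpha^k$ stretching along some unit vector $\theta$. By Claim \ref{cl:straight}, we can cut $\alpha^k$ into three successive parts, at points within a bounded distance of the trisection points of its chord. Let $\alpha_1^k$ be the first part and $\alpha_2^k$ the last. Both sequences are $W$-straight and stretch along $\theta$, and
\begin{equation}\label{eq:far}
\operatorname{dist}(\alpha_1^k,\alpha_2^k)\to\infty.
\end{equation}

\begin{claim}\label{cl:dir}
The functional $\langle\,\cdot\,;\theta^\perp\rangle$ is bounded on $\Delta$.
\end{claim}

\begin{proof}
Otherwise some trajectory $\beta$ splits into successive parts $\beta_1,\beta_2$ with
$$\abs{\smash{\langle\delta(\beta_i)\,;\theta^\perp\rangle}}>2(W+G+2),\qquad i=1,2.$$
By Lemma \ref{lem:long}, for large $k$ there are $v,v'\in\Z^2$ such that $\alpha_2^k$ cuts $\beta_1+v$ and $\alpha_1^k$ cuts $\beta_2+v'$, both with margin $G$. Claim \ref{cl:cut} and Lemma \ref{lem:two} give $v=v'$. So a translate of $\beta$ meets both $\alpha_1^k$ and $\alpha_2^k$, contradicting \eqref{eq:far}.
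\end{proof}

By \eqref{eq:N}, the slope of $\theta$ is irrational.

\begin{claim}\label{cl:sign}
The functional $\langle\,\cdot\,;\theta\rangle$ is bounded below on $\Delta$.
\end{claim}

\begin{proof}
If $\mc L=\{\ell\}$, then $\ell(\theta)>0$ by Claim \ref{cl:graph}. As $\ell$ is bounded below on $\Delta$, the result follows from Claim \ref{cl:dir}.

Otherwise all leaves have diameter at most $C$, and Lemma \ref{lem:PB} is available. For $u\in\Z^2$ with $0<\norm u\le C_1$, let $\ell_u$ be the functional with $\ell_u(u)=0$ and $\ell_u(\theta)>0$. By Claim \ref{cl:dir}, there is $L>C_1$ such that for all these $u$, all $w\in\Delta$ and both signs,
$$\pm\langle w\,;\theta\rangle\ge L\quad\Longrightarrow\quad\pm\ell_u(w)\ge C_2.$$

Let $\alpha,\beta$ be trajectories with $\langle\delta(\alpha)\,;\theta\rangle\ge L$ and $\langle\delta(\beta)\,;\theta\rangle\le-L$. Then $\alpha$ contains a short return $\alpha_0$. By Lemma \ref{lem:PB}, two of $\alpha_0$, $\alpha+v_1$, $\beta+v_2$ cross, for some $v_1\ne0$ and $v_2$. Proposition \ref{pro:self} excludes the pair $\alpha_0$, $\alpha+v_1$. In the other two cases, $\alpha$ crosses an integer translate of $\beta$.

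If the claim were false, some trajectory would split into successive parts $\beta_1,\beta_2$ with $\langle\delta(\beta_i)\,;\theta\rangle\le-L$. By the previous paragraph and Lemma \ref{lem:two}, for large $k$ there would be a single $v\in\Z^2$ such that $\alpha_2^k$ crosses $\beta_1+v$ and $\alpha_1^k$ crosses $\beta_2+v$. But crossing trajectories are at distance at most $C$: transverse paths across their gates meet, and the leaf through a common point meets both lifted trajectories. This contradicts \eqref{eq:far}.
\end{proof}

By Claims \ref{cl:dir} and \ref{cl:sign}, the set $\Delta$ lies within a bounded distance of the half-line $\{t\theta:t\ge0\}$. This proves Theorem \ref{th:D}. \qed

\section{Proofs of Theorems \ref{th:A}, \ref{th:B} and \ref{th:C}}\label{sec:ABC}

\begin{proof}[Proof of Theorem \ref{th:A}]
Every ergodic measure has rotation vector $(0,0)$, so $\hat f$ has a fixed point by a theorem of Franks \cite{Franks}. Also, \eqref{eq:H} holds and $\fix(f)=\pi(\fix(\hat f))$. If this set is essential but not fully essential, Lemma \ref{lem:annular} gives (ii). If it is inessential, Theorem \ref{th:D} gives (ii) or (iii). In (ii), negative values of $n$ are covered by replacing $z$ with $\hat f^n(z)$.
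\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
Since $f$ has a periodic point, some lift $\hat g=\hat f^k-w$ of a power of $f$ has a fixed point, where $w\in\Z^2$. Put $K=\pi(\fix(\hat g))\subset\fix(f^k)$. Note that $f$ has bounded deviations in a given direction if one of its powers does. Assume that the rotation set has empty interior.

If $\hat g$ does not satisfy \eqref{eq:H}, then $\rho(\hat g)$ is a segment containing two rational points. By the theorem of D\'avalos \cite{Davalos}, a homeomorphism with such a rotation set has bounded deviations in the direction perpendicular to the segment.

Suppose that $\hat g$ satisfies \eqref{eq:H}. If $K$ is fully essential, we are in case (i). Otherwise Lemma \ref{lem:annular} or Theorem \ref{th:D} gives (ii), according to whether $K$ is essential or not.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
In the previous proof, only the case where $K$ is fully essential needs attention. The set $K$ is the zero set of the real analytic map on $\T^2$ induced by $z\mapsto\hat g(z)-z$. So it is either $\T^2$ or a finite graph \cite{Loj}. Being essential, it contains a non-contractible simple loop, and Lemma \ref{lem:annular} applies to that loop. For the last assertion, a rational pseudo-rotation has a periodic point by \cite{Franks}, applied to an irrotational power.
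\end{proof}

\end{document}
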